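\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GEN}[1]{\langle #1\rangle}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Dic}{Dic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Zassenhaus Conjecture for $\PSL(2,q)$ over algebraic integers]{Zassenhaus Conjecture on torsion units holds for $\PSL(2,q)$ over every ring of algebraic integers}
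\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16U60, 16S34, 20C05, 20C20}

\begin{document}

\begin{abstract}
Let $G=\PSL(2,q)$, with $q$ a power of a prime $p$, and let $R$ be the ring of integers of a number field $F$. We prove that every torsion unit of augmentation $1$ in $RG$ is conjugate in $FG$ to an element of $G$. Margolis, del R\'io and Serrano had obtained this for $R=\Z$ and units of order coprime to $2q$. We also show that every finite group of such units is conjugate to a subgroup of $G$, apart from an explicit family of dicyclic groups, all of which occur for suitable totally imaginary $F$. Consequently, the strong form of the Zassenhaus Conjecture holds for $G$ over all rings of algebraic integers if and only if $q\not\equiv\pm1 \bmod 8$ or $p$ is a Fermat or Mersenne prime.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $R$ is the ring of integers of a number field $F\subseteq\mathbb C$. For a finite group $G$ we write $\V(RG)$ for the group of units of augmentation $1$ in $RG$. Much of the work on its torsion has been guided by the following statement, proposed by Zassenhaus \cite{Zas} for $R=\Z$.

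\begin{quote}
\textbf{Zassenhaus Conjecture for $RG$:} Every torsion element of $\V(RG)$ is conjugate in $FG$ to an element of $G$.
\end{quote}

Its \emph{strong form}, or Third Zassenhaus Conjecture, asks that every finite subgroup of $\V(RG)$ be conjugate in $FG$ to a subgroup of $G$. Over $\Z$ the strong form holds for nilpotent groups \cite{Wei91} and the conjecture itself holds for cyclic-by-abelian groups \cite{CMR}, but there are metabelian counterexamples \cite{EM18}.

Let $G=\PSL(2,q)$ with $q=p^f$ and $p$ prime. For $R=\Z$, conjugacy to a group element was proved by Hertweck for units of prime order different from $p$ \cite{Her07}, by Margolis for units of prime power order coprime to $p$ \cite{Mar}, and by Margolis, del R\'io and Serrano for all units of order coprime to $2q$ \cite[Theorem~1.1]{MRS}. This settled the case where $q$ is a Fermat or Mersenne prime. The character theoretic method of these papers does not suffice for units of order $2t$, with $t>3$ a prime \cite{RS}. Eisele and Margolis handled such units when $t\ne p$ and $t^2\nmid|G|$, and deduced the conjecture when $f\le2$ and one of $(q\pm1)/4$ is a prime \cite{EM22}. For non-cyclic groups of units see \cite{HHK,Mar}. Larger coefficient rings arise in the study of direct products \cite[Section~8]{Her08}, and were considered for groups of small order by B\"achle, Kimmerle and Serrano \cite{BKS}.

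Our main theorem removes from \cite[Theorem~1.1]{MRS} both the restriction on the order and the restriction to rational integers.

\begin{theorem}\label{Main}
Let $G=\PSL(2,q)$ for a prime power $q$ and let $R$ be the ring of integers of a number field $F$. Then every torsion element of $\V(RG)$ is conjugate in $FG$ to an element of $G$.
\end{theorem}

For finite subgroups the answer depends on the coefficients. For an odd integer $m>1$ let
$$\Dic_m=\GEN{c,h\mid c^m=h^4=1,\ hch^{-1}=c^{-1}}$$
be the dicyclic group of order $4m$, and consider the condition
\begin{equation}\label{Star}
q\equiv\pm1 \bmod 8\qquad\text{and}\qquad p\equiv\pm1\bmod 4m.
\end{equation}

\begin{theorem}\label{Subgroups}
Let $G=\PSL(2,q)$ and let $H$ be a finite subgroup of $\V(RG)$ which is not conjugate in $FG$ to a subgroup of $G$. Then $F$ has no real embedding and $H\cong\Dic_m$ for an odd $m>1$ satisfying \eqref{Star}.
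\end{theorem}

\begin{theorem}\label{Existence}
Let $G=\PSL(2,q)$ and let $m>1$ be an odd integer satisfying \eqref{Star}. Then $\Dic_m$ embeds in $\V(RG)$ for some number field $F$, although it does not embed in $G$.
\end{theorem}

The smallest instance is a group of order $12$ for $q=23$. For odd $p$, an odd $m>1$ with $p\equiv\pm1\bmod 4m$ exists unless $p-1$ or $p+1$ is a power of $2$. So the primes of \cite{MRS} reappear, this time in an exact criterion.

\begin{corollary}\label{Criterion}
The strong Zassenhaus Conjecture holds for $\PSL(2,q)$ over the ring of integers of every number field if and only if $q\not\equiv\pm1\bmod 8$ or $p$ is a Fermat or Mersenne prime.
\end{corollary}

The freedom in the coefficients also has consequences for integral group rings.

\begin{corollary}\label{Products}
For every prime power $q$ and every finite abelian group $A$, the strong Zassenhaus Conjecture holds for $\Z[\PSL(2,q)\times A]$. In particular it holds for $\Z\GL(2,2^f)$.
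\end{corollary}

The proof of Theorem~\ref{Main} has two ingredients. One is the counting of eigenvalues introduced by Luthar and Passi \cite{LP} and Hertweck \cite{Her07}. From \cite{MRS} we take the idea of looking at the first symmetric power on which a unit differs from a group element, and a divisibility argument credited there to Lenstra. Partial augmentations are no longer rational, and we compensate by reducing modulo all the primes above $p$. For this reason we make no claim about localizations of $R$. The other ingredient is a restriction on partial augmentations, obtained by applying Carlson's connectedness theorem \cite{Car} to the double action module.

Section~\ref{SecPre} contains notation and known results, and Section~\ref{SecMod} the restriction just mentioned. The three theorems are proved in Sections~\ref{SecMain}, \ref{SecSub} and~\ref{SecEx}.

\section{Preliminaries}\label{SecPre}

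For a prime $r$, we denote by $n_r$ the $r$-part of a positive integer $n$ and by $g_r$ the $r$-part of an element $g$ of finite order $|g|$. Let $G$ be a finite group. A sum over $g^G$ runs over representatives of conjugacy classes. The partial augmentation $\eps_g(u)$ of $u\in RG$ is the sum of the coefficients of $u$ on the class $g^G$. We write $u\approx g$ if $u$ and $g\in G$ have the same partial augmentations.

If $H$ is a finite subgroup of $\V(RG)$ and $\OO\supseteq R$ is a domain, the \emph{double action module} is $M=\OO G$, with $H\times G$ acting by $(h,g)x=hxg^{-1}$. Its character is
\begin{equation}\label{Double}
\chi_M(h,g)=|C_G(g)|\,\eps_g(h).
\end{equation}
It is free over $\OO G$, and the module of fixed points $M^G$ is the trivial $\OO H$-module $\OO$.

\begin{theorem}\label{Known}
Let $G$ be a finite group and let $u\in\V(RG)$ have order $n$.
\begin{enumerate}
\item\label{KOrder} If $u\neq1$ then $\eps_1(u)=0$. If $\eps_g(u)\ne0$ then $|g|$ divides $n$ \cite[Section~2]{Her07}.
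\item\label{KCong} For every prime $r$ and $y\in G$ we have
$\eps_y(u^r)\equiv\big(\sum_{g^G:\,g^r\in y^G}\eps_g(u)\big)^r \bmod rR$.
\item\label{KCrit} {\rm(cf.\ \cite{MRSW})} Let $H\le\V(RG)$ be finite and let $\phi\colon H\to G$ be a homomorphism with $h\approx\phi(h)$ for all $h\in H$. Then $\phi$ is conjugation by a unit of $FG$. Moreover, if for every $c\ge 1$ there is $g_c\in G$ with $u^c\approx g_c$, then $u$ is conjugate in $FG$ to $g_1$.
\item\label{KBrauer} \cite[Theorem~3.2]{Her07} Let $\mathfrak p$ be a maximal ideal of the ring $\overline\Z$ of all algebraic integers with $n\notin\mathfrak p$. Let $\Theta$ be a representation of $G$ over $\overline\Z/\mathfrak p$ with Brauer character $\psi$. Then the Brauer character of the resulting representation of $\GEN u$ is $v\mapsto\psi(v):=\sum_{g^G}\eps_g(v)\psi(g)$, summed over the classes of elements of order dividing $n$.
\item\label{KWall} There is $g\in G$ such that $\det\Theta(u)=\det\Theta(g)$ for every $\Theta$ as in \eqref{KBrauer}.
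\end{enumerate}
\end{theorem}

As these facts are often stated only for $R=\Z$, we comment on the general case. The algebraic integer $\eps_1(u)$ is the mean of the eigenvalues of $u$ on the regular module, so it vanishes unless $u$ is a scalar. The second part of \eqref{KOrder} also follows from \eqref{Double} and (V2) below. Part \eqref{KCong} holds because the $r$-th power map is additive modulo $rRG+[RG,RG]$. In \eqref{KCrit}, the double action modules over $F$ of the inclusion and of $\phi$ are isomorphic by \eqref{Double}, and an isomorphism is left multiplication by a unit. For the last sentence of \eqref{KCrit}, note that $g_c$ is conjugate to $g_1^c$ by \eqref{KCong}. Part \eqref{KBrauer} follows from \eqref{KOrder} and the surjectivity of the decomposition map. Finally, a theorem of Wall \cite{Wal}, \cite[Theorem~7.4]{Oli} states that the torsion subgroup of $K_1(RG)$ is generated by $SK_1(RG)$, $G$ and the roots of unity of $F$. As $u$ has augmentation $1$, this gives \eqref{KWall} for ordinary representations, and hence for modular ones by the same surjectivity.

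From now on $G=\PSL(2,q)$ with $q=p^f$. We fix a maximal ideal of $\overline\Z$ above $p$ and use it to identify $\overline\F_p^\times$ with a group of complex roots of unity. The \emph{type} of a $p'$-element $g\in\PGL(2,q)$ is the ratio $\xi_g$ of the two eigenvalues of a matrix representing it. It is defined up to inversion and has order $|g|$. The following facts, as well as Dickson's list of the subgroups of $G$, can be found in \cite[II.8]{Hup} and \cite{Bon}.

\begin{theorem}\label{Group}
Let $G=\PSL(2,q)$.
\begin{enumerate}
\item\label{GClasses} An element of order divisible by $p$ has order $p$. Two $p'$-elements of $G$ are conjugate if and only if they have the same type. The same holds in $\PGL(2,q)$, except for involutions. Every cyclic $p'$-subgroup of $G$ is inverted by an involution of $G$ outside it. The centralizer of an element of prime order $r$ is abelian, unless $r=2\ne p$, in which case it is dihedral.
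\item\label{GBorel} The upper triangular matrices form a subgroup $B=P\rtimes D$, where $P=(\F_q,+)$ is a Sylow $p$-subgroup and $D$ is the group of squares of $\F_q^\times$, acting by multiplication. In characteristic $p$ the permutation module on $G/B$ is the direct sum of the trivial module and the Steinberg module $\mathrm{St}$, which is simple and projective.
\item\label{GSym} For $j\ge0$, the $2j$-th symmetric power of the natural module is a representation $\Theta_j$ of $G$ in characteristic $p$, with determinant $1$ and Brauer character $g\mapsto\sum_{i=-j}^j\xi_g^i$. For odd $q$, the representation $\Theta_1$ extends to an isomorphism $\PGL(2,q)\to\mathrm{SO}(3,q)$.
\item\label{GChars} Let $q\equiv\epsilon\bmod4$ with $\epsilon=\pm1$, and let $T\le G$ be a cyclic subgroup of order $(q-\epsilon)/2$. Every element of even order is conjugate into $T$. Let $\lambda_0$ be the character of order $2$ of $T$. On $T\setminus\{1\}$ the irreducible characters of $G$ are as follows. The trivial and Steinberg characters are constant. For each pair $\{\lambda,\lambda^{-1}\}$ of linear characters of $T$ with $\lambda^2\ne1$ there is a character $\chi_\lambda$, of degree $q+\epsilon$, equal to $\epsilon(\lambda+\lambda^{-1})$. Two characters are equal to $\epsilon\lambda_0$. All others vanish.
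\end{enumerate}
\end{theorem}

\section{Module theoretical results}\label{SecMod}

Let $r$ be a prime and $H$ a finite subgroup of $\V(RG)$. Let $\OO\supseteq R$ be the ring of integers of a finite extension of $\Q_r$, let $k$ be the algebraic closure of its residue field, and let $M=\OO G$ be the double action module. We take $\OO$ so large that the indecomposable summands of the restrictions of $M$ to subgroups of $H\times G$ remain indecomposable over every finite extension of $\OO$. As $M^G$ has rank $1$, in a decomposition of the $\OO[H\times G]$-lattice $M$ exactly one indecomposable summand $M_0$ satisfies $M_0^G\ne0$. If $r$ divides $|H|$ then $M_0$ is not projective, since $M_0^G=\OO$ is not projective over $H$.

For a finite group $\Gamma$ let $V_\Gamma$ be the maximal ideal spectrum of $H^*(\Gamma,k)$, or of its even part if $r$ is odd. For an $\OO\Gamma$-lattice $X$ put $\overline X=k\otimes_\OO X$, and let $V_\Gamma(X)\subseteq V_\Gamma$ be the support variety of $\overline X$, a closed cone. We use the following standard facts \cite[Chapter~5]{Ben}.
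\begin{enumerate}
\item[(V1)] $X$ is projective if and only if $V_\Gamma(X)=0$. For $\Gamma'\le\Gamma$ there is a finite map $V_{\Gamma'}\to V_\Gamma$. Restriction of lattices corresponds to taking preimages and induction to taking images. The variety $V_\Gamma(X)$ is the union of the images of the $V_E(X)$, for the elementary abelian $r$-subgroups $E$, and $V_E=k\otimes_{\F_r}E$.
\item[(V2)] A subgroup $Z$ of order $r$ determines a line in $V_\Gamma$, and non-conjugate subgroups determine different lines. The lattice $X$ is projective over $Z$ if and only if this line is not contained in $V_\Gamma(X)$. In that case $X$ is projective over every cyclic group $\GEN\gamma\supseteq Z$, and so $\chi_X(\gamma)=0$.
\item[(V3)] $V_\Gamma(X)$ contains the zero set of the annihilator of $H^*(\Gamma,\overline X)$, with equality if $\Gamma$ is an $r$-group.
\end{enumerate}

\begin{lemma}\label{Connected}
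Let $X$ be an indecomposable summand of the restriction of $M$ to $\Gamma\le H\times G$. Then $V_\Gamma(X)$ is not the union of two non-zero closed cones meeting only in $0$.
\end{lemma}

\begin{proof}
Otherwise, by Carlson's theorem \cite{Car}, $\overline X=X_1\oplus X_2$ where the varieties of $X_1$ and $X_2$ are the two cones. Then $X_1^*\otimes X_2$ is projective, so $\Ext^1_{k\Gamma}(X_1,X_2)=\Ext^1_{k\Gamma}(X_2,X_1)=0$. After a finite extension of $\OO$, with uniformizer $\pi$, the decomposition is defined over the residue field. Thus $X$ affords a representation by block matrices whose off-diagonal blocks are divisible by $\pi^i$, with $i=1$. Dividing these blocks by $\pi^i$ and reducing modulo $\pi$ gives two $1$-cocycles, which are coboundaries. Hence conjugation by a matrix congruent to $1$ modulo $\pi^i$ makes the blocks divisible by $\pi^{i+1}$. Iterating and passing to the limit decomposes $X$, a contradiction.
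\end{proof}

We also need Weiss's theorem \cite{Wei88}, \cite[Appendix]{Seh}: if $S$ is a finite $r$-group then every finite group of units of augmentation $1$ in $\OO S$ is conjugate in $\OO S$ to a subgroup of $S$.

\begin{proposition}\label{Local}
Let $H$ be a finite nilpotent subgroup of $\V(RG)$ with exactly one subgroup of order $r$. Then there is a homomorphism $\phi$ from $H$ to an $r$-subgroup of $G$, injective on the Sylow $r$-subgroup of $H$, such that
\begin{equation}\label{LocalEq}
\sum_{g^G:\,g_r\in y^G}\eps_g(h)=\eps_y(\phi(h))\qquad\text{for all }h\in H,\ y\in G\text{ with }|y|=|h_r|>1.
\end{equation}
\end{proposition}

\begin{proof}
Let $Q$ be the Sylow $r$-subgroup of $H$, let $z\in Q$ have order $r$ and put $\Gamma=H\times G$. Note that $z$ is central in $H$. Fix $t\in G$ of order $r$. By Theorem~\ref{Group}.\eqref{GClasses} we have $C:=C_G(t)=K\rtimes S$, with $K$ an $r'$-group and $S$ an $r$-group. The normalizer of $Z=\GEN{(z,t)}$ in $\Gamma$ is $N=H\times C$.

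Every elementary abelian $r$-subgroup of $N$ lies in some $\GEN z\times E$ with $E\le C$ elementary abelian. As $M$ is free over $E$, the cone $V_{\GEN z\times E}(M)$ meets the hyperplane $V_E$ only in $0$. Hence $V_N(M)$ is a finite union of lines. Write $M=X\oplus M'$ over $N$, where $M'$ is projective over $Z$ and no indecomposable summand of $X$ is. By Lemma~\ref{Connected}, $V_N(X)$ is contained in the line of $Z$. In particular $X$ is projective over every other subgroup of order $r$ of $N$.

Let $Y=\Ind_N^\Gamma X$. By the Mackey formula, $Y=X\oplus Y'$ over $N$, with $Y'$ projective over $Z$. The inclusion $X\to M$ and the projection $M\to X$ give, by adjunction, $\Gamma$-homomorphisms $\alpha\colon Y\to M$ and $\beta\colon M\to Y$. Both are isomorphisms in the stable category of $\OO Z$-lattices, since $M'$ and $Y'$ vanish there. By Fitting's lemma $Y=Y_1\oplus Y_2$, where $\beta\alpha$ is invertible on $Y_1$ and topologically nilpotent on $Y_2$. So $Y_1$ is isomorphic to a summand of $M$. The stable endomorphism ring of $Y_2$ over $Z$ has an invertible nilpotent element, so $Y_2$ is projective over $Z$. As $V_\Gamma(Y)$ is contained in the line of $Z$, it follows that $Y_2$ is projective.

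We have $X^C\cong Y^G=Y_1^G\oplus Y_2^G$ as $\OO H$-lattices, with $Y_2^G$ projective. The summand $X^K$ of $X$ has no projective summand. Hence neither has its restriction to $Q\times S$, the normal Sylow subgroup of $N/K$, and the sum of the elements of $Q\times S$ annihilates $\overline{X^K}$. Since $X^K$ is free over $S$, the sum of the elements of $Q$ annihilates $\overline{X^C}$. Therefore $Y_2^G=0$, and $X^C\cong Y_1^G$ is either $0$ or the trivial lattice $\OO$.

Call $t$ \emph{relevant} in the second case. Then $M_0$ is a summand of $Y_1$, so $V_\Gamma(M_0)$ is the line of $Z$. By (V2), all relevant elements are conjugate. For relevant $t$ the lattice $X^K$ is free of rank $1$ over $\OO S$, and $H$ acts on it through units of augmentation $1$. By Weiss's theorem, $X^K$ is $\OO S$ with the action $(h,s)x=\phi_t(h)xs^{-1}$, for some homomorphism $\phi_t\colon H\to S$.

Now let $h$ and $y$ be as in \eqref{LocalEq}. Write $z=h_r^j$ and take $t=y^j$. We may assume that $y\in S$. As $t\in\GEN y$ and $C$ is abelian or dihedral, $C_G(y)=K\rtimes C_S(y)$. By \eqref{Double}, and by (V2) applied to $M'$, the left side of \eqref{LocalEq} equals
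$$\frac1{|C_G(y)|}\sum_{x\in K}\chi_M(h,yx)=\frac1{|C_G(y)|}\sum_{x\in K}\chi_X(h,yx)=\frac{\chi_{X^K}(h,y)}{|C_S(y)|}.$$
This is $1$ if $t$ is relevant and $y$ is conjugate in $S$ to $\phi_t(h)$, and it is $0$ otherwise.

By Theorem~\ref{Known}.\eqref{KOrder}, $\eps_{t_0}(z)\ne0$ for some $t_0$ of order $r$. Taking $h=z$ and $y=t_0$ shows that $t_0$ is relevant and that $\phi=\phi_{t_0}$ maps $z$ to $t_0$. So $\phi$ is injective on $Q$. For general $h$ and $y$ we have $\phi(h)^j=t_0$. If $y^j$ is not conjugate to $t_0$ then both sides of \eqref{LocalEq} vanish. Otherwise we may assume that $y^j=t_0$ and $y\in S$. Then an element of $G$ conjugating $y$ to $\phi(h)$ lies in $C$, so these elements are conjugate in $G$ if and only if they are conjugate in $S\cong C/K$. This proves \eqref{LocalEq}.
\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{SecMain}

Let $u\in\V(RG)$ have order $n>1$. By Theorem~\ref{Known}.\eqref{KCrit} it suffices to prove, for every such $u$, that $u\approx g$ for some $g\in G$. For a prime $r\mid n$ let $g^{(r)}$ be the element $\phi(u)$ given by Proposition~\ref{Local} for $H=\GEN u$. It has order $n_r$.

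Suppose that $p\mid n$. Then $n_p=p$, and \eqref{LocalEq} says that $\eps_y(u)=\eps_y(g^{(p)})$ for all $y$ of order $p$. Theorem~\ref{Known}.\eqref{KCong} gives $\eps_1(u^p)\ne0$. Hence $n=p$ and $u\approx g^{(p)}$.

From now on $p\nmid n$. By induction on $n$, the unit $u^c$ is conjugate in $FG$ to an element of $G$ whenever $\gcd(c,n)>1$, and we may speak of its type. Let $U=(\Z/n\Z)^\times$. For $a\in U$, $j\ge0$ and $g\in G$ with $g^n=1$ put
$$\psi_{j,a}(g)=\sum_{i=-j}^j\xi_g^{ai}.$$
These are the values of the Brauer character of $\Theta_j$ relative to a Galois conjugate of our maximal ideal. By Theorem~\ref{Known}.\eqref{KBrauer} and \eqref{KWall}, \emph{each $\psi_{j,a}$ defines a character of $\GEN u$ of degree $2j+1$ and determinant $1$}.

We choose a primitive $n$-th root of unity $\zeta$ as follows.
\begin{itemize}
\item If $n$ is a power of a prime $r$, let $\zeta$ be a type of $g^{(r)}$.
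\item If $n=rs$ with $r\ne s$ primes, let $\zeta$ be the product of a type of $u_r$ and a type of $u_s$.
\item In the remaining cases let $r\ne s$ be primes dividing $n$, and consider the three eigenvalues of $u$ for $\psi_{1,a}$. Their product is $1$. By induction they generate a group of order $n$, one of them is an $r$-th root of unity and one is an $s$-th root of unity. If neither of these were $1$ then $n$ would divide $rs$. So the eigenvalues are $1,\eta(a),\eta(a)^{-1}$, with $\eta(a)$ of order $n$. Let $\zeta=\eta(1)$.
\end{itemize}
In all cases $u^c$ has type $\zeta^c$ whenever $\gcd(c,n)>1$, and $g^{(r)}$ has type $\zeta_r$, the $r$-part of $\zeta$. To see this, use \eqref{LocalEq} for the powers of $u_r$.

Let $\delta_x$ be the characteristic function of $x\in\Z/n\Z$. Writing $\xi_g=\zeta^{x(g)}$ when $g^n=1$, we set
$$\mu=\sum_{g^G}\eps_g(u)(\delta_{x(g)}+\delta_{-x(g)}),\quad \nu=\mu-\delta_1-\delta_{-1},\quad \Omega(X)=\sum_{x=0}^{n-1}\nu(x)X^x,\quad\omega_i=\Omega(\zeta^i).$$
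As the type determines the class, it is enough to show that $\nu=0$, that is, that every $\omega_i$ vanishes. We have
\begin{equation}\label{Basic}
\omega_0=0,\qquad\omega_{-i}=\omega_i,\qquad\sum_{i\in\Z/n\Z}\omega_i=n\nu(0)=0.
\end{equation}
By \eqref{LocalEq}, the sum of $\nu$ over a residue class modulo $n_r$ is $0$ if the class is coprime to $r$. Hence, for every prime $r\mid n$,
\begin{equation}\label{Periodic}
\omega_{i+n/r}=\omega_i\quad\text{if }n/n_r\text{ divides }i.\qquad\text{In particular, }\omega_i=0\text{ if }\zeta^i\text{ has prime order.}
\end{equation}

Since $\psi_{j,a}(u)=\sum_{i=-j}^j\zeta^{ai}+\sum_{i=1}^j\omega_{ai}$, every $\omega_i$ lies in $\Z[\zeta]$. So do the algebraic integers $\nu(x)$, by Fourier inversion. For $y\in\Z/n\Z$ put
$$\Delta_i(y)=\tfrac1n\Tr_{\Q(\zeta)/\Q}(\omega_i\zeta^{-y}),\qquad\text{so that}\qquad\omega_i=\sum_y\Delta_i(y)\zeta^y.$$
As $\psi_{j,a}(u^c)=\sum_{i=-j}^j\zeta^{aic}$ for $\gcd(c,n)>1$, the multiplicity of $\zeta^y$ as an eigenvalue of $u$ for $\psi_{j,a}$ is
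\begin{equation}\label{Mult}
|\{i:\ -j\le i\le j,\ ai\equiv y\bmod n\}|+\sum_{i=1}^j\Delta_{ai}(y).
\end{equation}
In particular each $\Delta_i$ is integer valued. By an \emph{$r$-coset} we mean a coset of the subgroup of order $r$ of $\Z/n\Z$.

\begin{lemma}\label{Cosets}
Let $r$ be a prime dividing $n$. Then $\Delta_i$ has sum $0$ on every $r$-coset. If $r^e$ divides $\omega_i$ then $\Delta_i$ is constant modulo $r^e$ on every $r$-coset. In particular, if $n$ is even and $4$ divides $\omega_i$ then all the values of $\Delta_i$ are even.
\end{lemma}

\begin{proof}
The first statement is clear from the definition. The trace from $\Q(\zeta_r)$ to $\Q$ of a power of $\zeta_r$ is $n_r-n_r/r$, $-n_r/r$ or $0$, according as its order is $1$, $r$ or larger. So if $\eta^r=1$ then $\Tr_{\Q(\zeta)/\Q}$ maps $(1-\eta)\Z[\zeta]$ into $n_r\Z$. This gives the second statement. The third follows from the first two, as $\Delta_i(y+n/2)=-\Delta_i(y)$.
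\end{proof}

\begin{lemma}\label{TwoPrimes}
If $n=rs$ with $r\ne s$ primes, then $\nu=0$ for one of the permitted choices of $\zeta$.
\end{lemma}

\begin{proof}
Let $r$ be odd. By \eqref{Periodic}, $\omega_i=0$ for $i\notin U$, so $\sum_{a\in U}\Delta_a(0)=0$ by \eqref{Basic}. The three eigenvalues of $u_r$ for $\psi_{1,a}$ are distinct, so $\Delta_a(0)\le0$ by \eqref{Mult}. Hence $\Delta_a(0)=0$ for all $a\in U$, and the eigenvalues of $u$ for $\psi_{1,a}$ are $1,\eta,\eta^{-1}$ with $\eta=\zeta_r^a\zeta_s^{\pm a}$. Inverting $\zeta_s$ if necessary, we obtain
$$\omega_1=0,\qquad\omega_a\in\{0,\,-(\zeta_r^a-\zeta_r^{-a})(\zeta_s^a-\zeta_s^{-a})\}\quad(a\in U).$$
This finishes the proof if $s=2$. Let $s$ be odd, and let $\mathcal M(\beta)$ be the mean of $|\beta'|^2$ over the Galois conjugates $\beta'$ of $\beta\in\Z[\zeta]$. Then $\mathcal M(\beta)\ge1$ for $\beta\ne0$, and $\mathcal M(\omega_a)\le\frac{2r}{r-1}\cdot\frac{2s}{s-1}=4n/|U|$. By Parseval's identity and $\omega_1=0$,
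$$\sum_x\mathcal M(\nu(x))=\frac1n\sum_{a\in U}\mathcal M(\omega_a)<4.$$
So $\nu$, seen as an $r\times s$ matrix, has at most three non-zero entries. Its row and column sums vanish, because $\omega_i=0$ for $i\notin U$. Hence $\nu=0$.
\end{proof}

We may now assume that $n$ is not a product of two distinct primes. Suppose that $\nu\ne0$. Let $d\ge1$ be minimal such that $\omega_{ad}\ne0$ for some $a\in U$, and fix such an $a$. Then $d$ divides $n$. By \eqref{Basic} and \eqref{Periodic}, $m=n/d$ is neither $1$ nor a prime, so $d\le n/4$. Put
$$\Delta(y)=\Delta_{ad}(ay),\qquad Y=\{y:\Delta(y)<0\},\qquad I=\{-d,\dots,d\}\subseteq\Z/n\Z.$$
As $\Delta$ is non-zero with sum $0$, the set $Y$ is not empty. By \eqref{Mult} with $j=d$ and the minimality of $d$, we have $Y\subseteq I$ and $\Delta=-1$ on $Y$. In the same way
\begin{equation}\label{Twist}
Y\subseteq bI\quad\text{for every }b\in U\text{ with }\omega_{abd}=\omega_{ad}.
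\end{equation}

\begin{lemma}\label{Small}
$d\le2$.
\end{lemma}

\begin{proof}
For every prime power $r^e>1$ dividing $d$, the polynomial $\Omega$ vanishes at all the primitive $mr^e$-th roots of unity, by the minimality of $d$. So it is divisible in $R[X]$ by the product of the corresponding cyclotomic polynomials $\Phi_{mr^e}$. The value of $\Phi_{mr^e}$ at a primitive $m$-th root of unity is divisible by $r$ \cite[Lemma~3.1]{MRS}. Hence $d$ divides $\omega_{ad}$. As $\Delta$ takes the value $-1$, Lemma~\ref{Cosets} shows that $4\nmid d$.

Suppose that an odd prime $r$ divides $d$. On an $r$-coset meeting $Y$, the values of $\Delta$ are at least $-1$, are congruent to $-1$ modulo $r$ and have sum $0$. So one of them is $r-1$ and the other $r-1$ points lie in $Y\subseteq I$. Thus $(r-2)n/r\le2d\le n/2$, which forces $r=3$ and $m\in\{4,6\}$. But then $n$ is even, and as $\Delta$ takes the value $2$ it also takes the value $-2$, a contradiction.
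\end{proof}

We reach a contradiction in each of three cases.

\smallskip
\underline{Assume that $n$ is a power of a prime $r$.} Then $r^2\mid m$. If $m=4$ then $\omega_i=0$ for $i\neq\pm d$, and \eqref{Basic} gives $\omega_{\pm d}=0$, which is false. So $m\ne4$, whence $2d<n/r$ and $I$ contains no $r$-coset. By \eqref{Periodic}, the inclusion \eqref{Twist} holds for all $b$ in the group of classes congruent to $1$ modulo $m/r$. Hence $y+(m/r)y\Z\subseteq I$ for $y\in Y$. If $0<|y|\le d$ then $(m/r)y\not\equiv0\bmod n$, so this set contains an $r$-coset. Therefore $Y=\{0\}$ and $\Delta=\delta_y-\delta_0$ for some $y\ne0$. By \eqref{Mult}, the determinant of $u$ for $\psi_{d,a}$ is $\zeta^{ay}\ne1$, a contradiction.

\smallskip
\underline{Assume that $n$ is not a prime power and $d=1$.} Write $\eta(a)=\zeta^{ab}$. Then $b\not\equiv\pm1\bmod n$, while $b\equiv\pm1\bmod n/r$ for every prime $r\mid n$, because $u^r$ has type $\zeta^r$. Distinct primes must give opposite signs. So $n$ has exactly two prime divisors $r$ and $s$, and $n/rs$ divides $2$. As $n\ne rs$, we have $n=4r$ with $r$ odd.

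Put $\alpha_i=\zeta^i+\zeta^{-i}$. For every $i\in U$ we have $\eta(i)^2=\zeta^{\pm2i}$, so $\sum_x\mu(x)\zeta^{ix}=s_i\alpha_i$ with $s_i=\pm1$. Here $s_1=1$ and $s_a=-1$. Since $\mu$ is even and $\alpha_{\pm r}=0$, Fourier inversion gives
$$\beta:=\mu(1)-\mu(1+2r)=\frac1n\sum_{i\in U}s_i\alpha_i^2,\qquad\text{while}\qquad\frac1n\sum_{i\in U}\alpha_i^2=1.$$
The $\alpha_i^2$ are totally positive, so all the conjugates of the algebraic integer $\beta$ have absolute value less than $1$. Thus $\beta=0$. On the other hand, Theorem~\ref{Known}.\eqref{KCong} at the class of type $\zeta^2$ gives $(\mu(1)+\mu(1+2r))^2\equiv1\bmod2R$, a contradiction.

\smallskip
\underline{Assume that $n$ is not a prime power and $d=2$.} Let $r$ be any odd prime dividing $n$ and let $y\in Y$. The $r$-coset of $y$ contains a point where $\Delta$ is positive. Adding $n/2$ to it, we get $y'\in Y$ such that $y-y'$ has order $2r$. Thus $n=2r\gcd(n,y-y')$ with $y,y'\in\{-2,\dots,2\}$ distinct, and so $n\in\{4r,6r,8r\}$. If $n=6r$ then the same argument for the prime $3$ gives $n=18$. In that case \eqref{Periodic} and \eqref{Twist} yield $Y\subseteq I\cap7I=\{0\}$, although $|Y|\ge2$.

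So $n\in\{4r,8r\}$. The polynomial $\Omega$ is divisible by $\Phi_n\Phi_r$, by the minimality of $d$ and \eqref{Periodic}. Let $\eta=\zeta^{2a}$. Then $2$ divides $\Phi_n(\eta)$, and $\Phi_r(\eta)=(\eta^r-1)/(\eta-1)$, where $\eta-1$ is a unit. So $2(\eta^r-1)$ divides $\omega_{2a}$. If $n=4r$ then $4$ divides $\omega_{2a}$, contrary to Lemma~\ref{Cosets}. If $n=8r$ then $|y-y'|=4$ above, so $Y=\{\pm2\}$ and $\omega_{2a}=-2(\eta+\eta^{-1})$. As $-\eta^2$ has order $r$, the number $\eta+\eta^{-1}$ divides $r$. Hence it is not divisible by $\eta^r-1=-1\pm\sqrt{-1}$. This contradiction completes the proof of Theorem~\ref{Main}. \qed

\section{Proof of Theorem~\ref{Subgroups}}\label{SecSub}

We use the notation of Section~\ref{SecMod} with $r=p$, and the subgroup $B=P\rtimes D$ of Theorem~\ref{Group}.\eqref{GBorel}. For a homomorphism $\phi\colon E\to P$ of elementary abelian groups, let $W_\phi\subseteq V_E\times V_P$ be the graph of its $k$-linear extension.

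\begin{lemma}\label{Linear}
Let $E\ne1$ be an elementary abelian normal $p$-subgroup of a finite group $H\le\V(RG)$. There are an injective homomorphism $\phi\colon E\to P$ and a homomorphism $H\to D$, $h\mapsto s_h$, such that $e\approx\phi(e)$ and $\phi(heh^{-1})=s_h\phi(e)$ for all $e\in E$ and $h\in H$. Moreover
$$V_{E\times P}(M_0)\subseteq\bigcup_{s\in D}W_{s\phi}.$$
\end{lemma}

\begin{proof}
As $\overline M$ is free over $G$, inflation is an isomorphism $H^*(H,\overline M{}^G)\to H^*(H\times G,\overline M)$. So the latter is a free $H^*(H,k)$-module, generated by the sum $m_0$ of the elements of $G$. The rule $Jm_0=\theta_H(J)m_0$ therefore defines a graded ring homomorphism $\theta_H\colon H^*(G,k)\to H^*(H,k)$. The map $\theta_E$ defined in the same way is $\theta_H$ followed by restriction to $E$.

Let $N=|D|$. The space $V_P$ has coordinates $x_i$, for $i\in\Z/f\Z$, with $x_i(g)=g^{p^i}$ for $g\in P=\F_q$. Each $x_i$ affords a faithful character of $D$. We regard $k[V_P]$ as a subring of $H^*(P,k)$, generated by Bocksteins if $p$ is odd. As $P$ is abelian with normalizer $B$, we have $k[V_P]^D\subseteq H^*(P,k)^D=H^*(G,k)$. Reducing $\theta_E$ modulo nilpotent elements gives a degree preserving homomorphism
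$$\theta\colon k[V_P]^D\to k[V_E]^H.$$
We claim that
\begin{equation}\label{Support}
J(w)=\theta(J)(v)\quad\text{for all }J\in k[V_P]^D\text{ and }(v,w)\in V_{E\times P}(M)\text{ with }w\ne0.
\end{equation}
Let $\mathcal H=H^*(E\times P,\overline M)$. By Shapiro's lemma,
$$\mathcal H^D=H^*(E\times B,\overline M)\cong H^*(E\times G,\overline M)\oplus\Ext^*_{k[E\times G]}(\mathrm{St},\overline M)$$
as $H^*(E\times G,k)$-modules. The first summand is annihilated by $J-\theta_E(J)$. The second is annihilated by $x_i^N\in H^*(G,k)$, since $\mathrm{St}$ is projective over $G$. Every $D$-eigenvector in $\mathcal H$ is moved into $\mathcal H^D$ by some $x_i^j$ with $0\le j<N$. Hence $(J-\theta_E(J))x_i^{2N}$ annihilates $\mathcal H$ for every $i$, and \eqref{Support} follows from (V3).

For $1\ne e\in E$, Theorem~\ref{Main} provides $g_e\in P\setminus\{0\}$ with $e\approx g_e$. By \eqref{Double} and (V2) we have $(e,g_e)\in V_{E\times P}(M)$, so
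\begin{equation}\label{Values}
\theta(J)(e)=J(g_e).
\end{equation}
Put $J_i=\theta(x_i^N)$ and $Q_i=\theta(x_i^px_{i+1}^{N-1})/J_{i+1}$. The rational function $Q_i$ is homogeneous of degree $p-1$ and satisfies $Q_i^N=J_i^p/J_{i+1}$. By \eqref{Values}, it takes the value $1$ at every $e\ne1$.

We show that $J_i=\ell_i^N$ for linear forms $\ell_i$. This is clear if $|E|=p$. Otherwise every polynomial of degree $p-1$ has sum $0$ over the points of $E$. If $Q_i$ were a polynomial its sum would be $|E|-1\ne0$. So $Q_i$ has a pole along some irreducible polynomial, whose $N$-th power then divides $J_{i+1}$. As $J_{i+1}$ is homogeneous of degree $N$, the assertion follows.

By \eqref{Values}, $\ell_0(e)^N=g_e^N$, so $\ell_0(e)\in Dg_e\subseteq\F_q^\times$ for $e\ne1$. Thus $\ell_0$ restricts to an injective homomorphism $\phi\colon E\to P$ with $e\approx\phi(e)$. Since $\ell_0^N$ is $H$-invariant, each $h\in H$ multiplies $\ell_0$ by an $N$-th root of unity, which gives $s_h$.

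The function $Q_i$ is a constant multiple of $\ell_i^p/\ell_{i+1}$, so $\ell_{i+1}$ and $\ell_i^p$ are proportional as functions on $E$. Inductively, $\ell_i$ is proportional to $x_i\circ\phi$ on $E$, and hence on $V_E$. For an invariant monomial $J$, comparing $N$-th powers now shows that $\theta(J)$ is proportional to $J\circ\phi$, and \eqref{Values} shows that they are equal. As the invariant monomials separate the $D$-orbits, \eqref{Support} gives
$$V_{E\times P}(M)\subseteq(V_E\times0)\cup\bigcup_{s\in D}W_{s\phi}.$$

Let $\widetilde M_0$ be the indecomposable summand with non-zero $G$-fixed points of the restriction of $M_0$ to $E\times G$. The images in $V_{E\times G}$ of $V_E\times0$ and of $\bigcup_sW_{s\phi}$ are closed cones meeting only in $0$, because the $x_i^N$ vanish on the first and have no common non-trivial zero on the second. By Lemma~\ref{Connected}, $V_{E\times G}(\widetilde M_0)$ lies in one of them. It is not the first, by (V3), because $x_0^N$ does not act nilpotently on $m_0$.

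To obtain the same for $M_0$, let $E_1$ be a Sylow $p$-subgroup of $H$. It has exponent $p$, by Theorem~\ref{Main}. Apply what we have proved about $\phi$ and $s_h$ to a maximal abelian normal subgroup of $E_1$. As $D$ is a $p'$-group, this subgroup is central in $E_1$, so it equals $E_1$. Thus $E_1\le C_H(E)$. The latter is a normal $p$-subgroup by Theorem~\ref{Main}, so $E_1$ is normal in $H$. We may therefore carry out the whole construction for $E_1$ and restrict to $E$; that is, we may assume that $E=E_1$. Then $V_{H\times G}(M_0)$ is the image of $V_{E\times P}(M_0)$, and the argument of the previous paragraph applies to $H\times G$ and $M_0$. This gives the last assertion.
\end{proof}

Let $L$ be the $kG$-module affording $\Theta_1$. We write $L_H$ for $L$ with the action of $H\subseteq RG$, and ${}_\phi L$ for its pullback along a homomorphism $\phi\colon H\to\PGL(2,q)$.

\begin{lemma}\label{Borel}
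Let $H\le\V(RG)$ be finite with $O_p(H)\ne1$. Then there is an embedding $\phi\colon H\to B$ with $h\approx\phi(h)$ for all $h\in H$. If $|H|_p>3$ then moreover $L_H\cong{}_\phi L$.
\end{lemma}

\begin{proof}
By the last paragraph of the previous proof, applied to the centre of $O_p(H)$, the group $H$ has a normal elementary abelian Sylow $p$-subgroup $E$, and $C_H(E)=E$. Apply Lemma~\ref{Linear} to $E$. The map $h\mapsto s_h$ is injective on a complement of $E$, so $\phi$ extends to an embedding $H\to B$. If $|E|\le3$ then every element outside $E$ is an involution and we are done. Let $|E|>3$. It suffices to prove that $L_H\cong{}_\phi L$, for then $\phi$ preserves the types of $p'$-elements.

By Lemma~\ref{Linear} and (V1), $M_0$ is projective over $H$. Since $M_0$ is indecomposable and $M_0^G\ne0$, the block idempotent of $\mathrm{St}$ annihilates it. Hence $M_0^B=M_0^G=\OO$, by Theorem~\ref{Group}.\eqref{GBorel}.

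Let $Y$ be a non-projective indecomposable summand of $M_0$ over $E\times B$. It is a summand of $\Ind_{E\times P}^{E\times B}X$ for a non-projective indecomposable summand $X$ of its restriction to $E\times P$. By Lemmas~\ref{Connected} and~\ref{Linear}, replacing $X$ by a $D$-conjugate, we have $0\ne V_{E\times P}(X)\subseteq W_\phi$. The $D$-conjugates of $X$ have distinct varieties and all occur in $Y$, so $Y\cong\Ind_{E\times P}^{E\times B}X$. Thus $X^P\cong Y^B\subseteq M_0^B$, and so $X$ is free of rank $1$ over $\OO P$. Each $e\in E$ acts on $X$ as multiplication by an element of $\OO P$ of augmentation $1$, whose coefficient at $g$ is $\chi_X(e,g)/q$. By (V2) this vanishes unless $g=\phi(e)$. Therefore $Y$ is the permutation lattice on the cosets of $E^*=\{(e,\phi(e)):e\in E\}$.

Let $M_1$ be the indecomposable summand of $M_0$ over $H\times B$ with $M_1^B\ne0$. It is not projective and $p\nmid[H:E]$, so it is a summand of $\OO[(H\times B)/E^*]$. The same holds for the lattice $\OO B$ with the action $(h,b)x=\phi(h)xb^{-1}$, which is indecomposable because it restricts to $Y$. Both lattices have non-zero fixed points under $H\times B$, and a transitive permutation lattice has only one such indecomposable summand. So they are isomorphic, and ${}_\phi L\cong M_1\otimes_{\OO B}L$ is a summand of
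$$M_0\otimes_{\OO B}L\cong(M_0\otimes_{\OO G}L)\oplus\big(M_0\otimes_{\OO G}(\mathrm{St}\otimes_kL)\big).$$
The last term is projective over $H$, since $\mathrm{St}\otimes_kL$ is projective over $G$ and $M_0$ over $H$. As $\dim L<|E|$, the module ${}_\phi L$ has no projective summand. Hence it is a summand of $M_0\otimes_{\OO G}L$, and so of $M\otimes_{\OO G}L=L_H$. The dimensions agree, so $L_H\cong{}_\phi L$.
\end{proof}

We can now prove Theorem~\ref{Subgroups}. Let $H\le\V(RG)$ be finite. By Theorem~\ref{Known}.\eqref{KCrit} we look for a homomorphism $\rho\colon H\to G$ with $h\approx\rho(h)$ for all $h$. By Lemma~\ref{Borel} we may assume that $O_p(H)=1$.

Let $L'$ be the direct sum of the composition factors of $L_H$ if $p$ is odd. If $p=2$, define $L'$ in the same way from the natural module of $G=\SL(2,q)$. By Theorem~\ref{Main}, a $p'$-element of $H$ has the same eigenvalues on $L'$ as a group element of its type. So $L'$ has determinant $1$, and its kernel is a normal $p$-subgroup, hence trivial. Its Brauer character is real and is invariant under raising eigenvalues to the $q$-th power. Therefore $L'=k\otimes L_0$ for a faithful self-dual semisimple $\F_qH$-module $L_0$. If $p=2$ this gives an embedding $\rho\colon H\to G$ which preserves types. As all involutions of $G$ are conjugate, we are done. So let $p$ be odd.

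\smallskip
\underline{Assume that $L_0$ has a non-degenerate invariant symmetric form.} All non-degenerate ternary quadratic forms over $\F_q$ are similar. So there is a type preserving embedding $\rho\colon H\to\PGL(2,q)$ with ${}_\rho L\cong L'$. By Theorem~\ref{Group}.\eqref{GClasses}, every element outside $H_0=\rho^{-1}(G)$ is an involution. If $H_0\ne H$, such an involution $w$ inverts $H_0$, which is thus an abelian $p'$-group. It is cyclic, as $\PGL(2,q)$ has no elementary abelian subgroup of order $8$. We redefine $\rho(w)$ to be an involution of $G\setminus\rho(H_0)$ inverting $\rho(H_0)$, and we are done.

So let $\rho(H)\le G$. It remains to deal with the $p$-elements. Let $E\ne1$ be a Sylow $p$-subgroup of $H$, and assume as we may that $\rho(E)\le P$. An element of order $p$ of $G$ acts on $L$ as a single Jordan block. So $L'$ is simple and $L_H\cong{}_\rho L$. Let $\phi\colon E\to P$ be given by Lemma~\ref{Borel} for the group $E$. We claim that $\rho|_E=c\phi$ for some $c\in\F_q^\times$. This is clear if $|E|=p$. Otherwise ${}_\rho L\cong{}_\phi L$ over $E$. The unique two-dimensional submodule of ${}_\phi L$ affords $e\mapsto\left(\begin{smallmatrix}1&\phi(e)\\0&1\end{smallmatrix}\right)$, which determines $\phi$ up to a scalar, and the claim follows. Conjugating $\rho$ by a diagonal element of $\PGL(2,q)$ we get $\rho|_E=\phi$, and then $h\approx\rho(h)$ for all $h\in H$.

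\smallskip
\underline{Assume that $L_0$ has no such form.} The module $L_0$ is a sum of self-dual simple modules and of modules $X\oplus X^*$, and the latter have symmetric forms. So some simple summand $X$ has a non-degenerate invariant alternating form but no symmetric one. Then $\dim X=2$, $L_0=X\oplus\F_q$, and $H$ embeds in $\SL(X)=\SL(2,q)$. Moreover $H$ is not abelian, since an irreducible abelian subgroup of $\SL(2,q)$ preserves the norm form of $\F_{q^2}$. By Proposition~\ref{Local}, $H$ has no quaternion subgroup of order $8$, because $G$ has none. So the image of $H$ in $\PSL(X)$ is not cyclic, contains no four-group and has no non-trivial normal $p$-subgroup. By Dickson's list it is dihedral of order $2m$, with $m>1$ odd and coprime to $p$. Thus $H\cong\Dic_m$.

Let $C$ be the cyclic subgroup of order $2m$ of $H$. By Theorem~\ref{Main}, $G$ has elements of orders $4$ and $2m$, so $8m$ divides $q-\epsilon$, with $\epsilon$ as in Theorem~\ref{Group}.\eqref{GChars}. On the tensor product of the natural module with its Frobenius twist, an element of type $\xi$ has the eigenvalues $\xi^{\pm(p+1)/2}$ and $\xi^{\pm(p-1)/2}$. The resulting character of $H$ takes a constant value $\pm2$ on $H\setminus C$, which consists of elements of order $4$. So one of the two characters of $H/C$ occurs in it, and a generator of $C$ has the eigenvalue $1$. Hence $p\equiv\pm1\bmod4m$, and \eqref{Star} holds.

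Finally we argue as is done in \cite[Theorem~2.1]{HHK} for the quaternion group. For a faithful character $\lambda$ of $T$, the character $\chi_\lambda$ restricts to $H$ as $\epsilon\vartheta$ plus $(q-\epsilon)/4m$ times the regular character, where $\vartheta$ is faithful and irreducible of degree $2$. So $\vartheta$, which has Frobenius--Schur indicator $-1$, occurs with odd multiplicity. But $\chi_\lambda$ is afforded by a real representation of $G$ \cite{Jan}. Therefore $F$ does not embed in $\mathbb R$. This completes the proof of Theorem~\ref{Subgroups}. \qed

\begin{proof}[Proof of Corollary~\ref{Products}]
We follow the idea of \cite[Section~8]{Her08}. Let $H\le\V(\Z[G\times A])$ be finite and $h\in H$. The image of $h$ in $\Z A$ is an element $a_h$ of $A$, by Theorem~\ref{Known}.\eqref{KOrder}. For $g\in G$ let $\beta_g=\sum_{x\in A}\eps_{(g,x)}(ha_h^{-1})x\in\Z A$. A linear character $\lambda$ of $A$ maps $ha_h^{-1}$ to a torsion element of $\V(RG)$, with $F$ cyclotomic, whose partial augmentations are the $\lambda(\beta_g)$. By Theorem~\ref{Main} these are $0$ or $1$. So $\beta_g$ is an idempotent of $\Z A$, that is, $0$ or $1$. Hence $h\approx(g_h,a_h)$ for some $g_h\in G$. By Theorem~\ref{Subgroups}, applied to the image of $H$ in $\Z G$, we can choose $h\mapsto g_h$ to be a homomorphism. Now Theorem~\ref{Known}.\eqref{KCrit} applies.
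\end{proof}

\section{Proof of Theorem~\ref{Existence}}\label{SecEx}

As in \cite{EM18}, we construct the units locally and then pass to a global ring. Assume \eqref{Star}, and let $H=\Dic_m$ and $C=\GEN{c,h^2}$. The group $H$ has a central involution and is neither cyclic nor dihedral, so it does not embed in $G$, by Theorem~\ref{Group}.\eqref{GClasses}.

In the notation of Theorem~\ref{Group}.\eqref{GChars}, $8m$ divides $q-\epsilon$. Choose $a,b\in T$ of orders $m$ and $4$, put $t=b^2$, and let $w\in G$ be an involution inverting $T$. Define a map $\gamma\colon H\to G$ as the embedding $c\mapsto a$, $h^2\mapsto t$ on $C$, and as the constant $b$ on $H\setminus C$. Let $F$ be the field of $|G|$-th roots of unity.

\begin{lemma}\label{LocalUnits}
Let $\OO$ be the completion of $R$ at a maximal ideal. There is a homomorphism $\sigma\colon H\to(\OO G)^\times$ such that $\chi\circ\sigma=\chi\circ\gamma$ for every irreducible character $\chi$ of $G$.
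\end{lemma}

\begin{proof}
Let $r$ be the residue characteristic. Suppose first that $r\ne p$. We define $\sigma$ block by block. Write $T=T_r\times T_{r'}$ and $\Lambda=\OO T_r$. We use the following description of the blocks \cite[Chapters~7 and~8]{Bon}. If $\lambda$ is a linear character of $T_{r'}$ with $\lambda^2\ne1$, the $\chi_{\lambda\kappa}$, for $\kappa$ a linear character of $T_r$, form a block. It is isomorphic to the matrix ring $M_{q+\epsilon}(\Lambda)$, with $\chi_{\lambda\kappa}$ corresponding to $\kappa\circ\operatorname{tr}$. We call these blocks \emph{generic}. For odd $r$, the $\chi_{\lambda_0\kappa}$ with $\kappa\ne1$, together with the two characters equal to $\epsilon\lambda_0$ on $T\setminus\{1\}$, form a union of blocks.

\underline{Generic blocks.} Let $\tau\colon T\to\Lambda^\times$ be the homomorphism which is the identity on $T_r$ and is $\lambda$ on $T_{r'}$. We need a $\Lambda H$-module, free of rank $q+\epsilon$ over $\Lambda$, on which each $x\ne1$ has trace $\epsilon(\tau(\gamma(x))+\tau(\gamma(x))^{-1})$. Let $X_1=\Ind_C^H(\tau\circ\gamma)$. Let $X_2$ and $X_3$ be the modules of rank $1$ on which $c$ acts trivially and $h$ acts as $\tau(b)^{-1}$ and $-\tau(b)$, respectively. The virtual module
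$$\epsilon\,([X_1]+[X_2]-[X_3])+\tfrac{q-\epsilon}{4m}\,[\Lambda H]$$
has the required rank and traces. Each $X_i$ is a quotient of $\Lambda H$, and the kernel is free over the local ring $\Lambda$. At most two of the $X_i$ have a negative sign and $(q-\epsilon)/4m\ge2$. So the virtual module is represented by an actual one.

\underline{The other blocks, for $r$ odd.} For each of them there is a sign $\delta$ such that $\chi(b)=\delta\chi(t)$ for all its characters. With $i=\sqrt{-1}$, take the images in the block of
$$\sigma(c)=a,\qquad\sigma(h)=\delta\left(\tfrac{1+t}2+i\,\tfrac{1-t}2\right)w.$$
Then $\sigma(h)^2=t$ and $\sigma(h)$ inverts $a$, so $\sigma$ is a homomorphism which agrees with $\gamma$ on $C$. For $x\notin C$, the element $\delta\sigma(x)$ is a linear combination of involutions with coefficient sum $1$. Hence $\chi(\sigma(x))=\delta\chi(t)=\chi(b)$.

\underline{The other blocks, for $r=2$.} Their characters satisfy $\chi(a^jb^{\pm1})=\chi(b)$ for all $j$. Write $1=e+e'+e''$ with orthogonal idempotents of $\OO\GEN a$, where $e$ belongs to the trivial character and $we'w=e''$. Take the images in the block of
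$$\sigma(c)=a,\qquad\sigma(h)=eb+(e'+te'')w.$$
Again $\sigma(h)^2=t$ and $\sigma(h)$ inverts $a$. For $y\in T$, every character vanishes at $e'yw=e'ywe''$, and likewise at $e''yw$. Hence $\chi(\sigma(xh))=\chi(e\gamma(x)b)=\chi(b)$ for $x\in C$.

\underline{The case $r=p$.} Lifting matrix units gives a subring $\prod_\varphi M_{\varphi(1)}(\OO)$ of $\OO G$, indexed by the irreducible Brauer characters $\varphi$. On it each $\chi$ equals $\sum_\varphi d_{\chi\varphi}\operatorname{tr}_\varphi$, where the $d_{\chi\varphi}$ are the decomposition numbers. So it suffices to show that every $\varphi\circ\gamma$ is a character of $H$.

By the case $r\ne p$, each $\chi\circ\gamma$ is a character, so $\varphi\circ\gamma$ is a virtual character. It restricts to a character of $C$ and is constant outside $C$. An irreducible character of $H$ which is non-trivial on $C$ has sum $0$ on $H\setminus C$, so its multiplicity in $\varphi\circ\gamma$ is non-negative. The two characters of $H/C$ have multiplicities $(n_0\pm\varphi(b))/2$, where $n_0$ is the dimension of the fixed space of $at$ on the module affording $\varphi$.

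By Steinberg's tensor product theorem \cite[Chapter~10]{Bon}, this module is a tensor product of Frobenius twists of symmetric powers of the natural module. The number of odd powers is an even number $2s$. A lift of $b$ to $\SL(2,q)$ has order $8$. Its Brauer character value has modulus $1$ on an even power and at most $\sqrt2$ on an odd power, so $|\varphi(b)|\le2^s$. A lift of $at$ has eigenvalues $\eta^{\pm1}$ of order $4m$, and $\eta^p=\eta^{\pm1}$ by \eqref{Star}. It therefore has the eigenvalue $1$ on each even factor, and both $\eta$ and $\eta^{-1}$ on each odd factor. Hence $n_0\ge2^s\ge|\varphi(b)|$, as required.
\end{proof}

The functions $\chi\circ\gamma$ are characters of $H$, and $F$ is a splitting field for $G$ and $H$. So there is a homomorphism $\sigma\colon H\to(FG)^\times$ with $\chi\circ\sigma=\chi\circ\gamma$ for all $\chi$. It is injective and its values have augmentation $1$. Over each completion $F_{\mathfrak r}$ it is conjugate to the homomorphism of Lemma~\ref{LocalUnits}, since the two afford equivalent representations in every simple component. Thus there are units $x_{\mathfrak r}$ of $F_{\mathfrak r}G$, almost all equal to $1$, with $x_{\mathfrak r}^{-1}\sigma(H)x_{\mathfrak r}\subseteq R_{\mathfrak r}G$. Let $X\subseteq FG$ be the lattice with completions $x_{\mathfrak r}R_{\mathfrak r}G$. It is a locally free right $RG$-module of rank $1$, and $\sigma(H)X=X$.

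Enlarging $F$, we may assume that $X$ is free over $R$. With respect to an $R$-basis, the determinant of the family $(xg)_{g\in G}$ is a homogeneous polynomial in the coordinates of $x\in X$. It takes a unit value over each completion, so its coefficients generate the unit ideal. By a theorem of Dade \cite{Dad}, a form with coprime algebraic integer coefficients takes a unit value at some point with algebraic integer coordinates. So, after enlarging $F$ once more, $X=xRG$ for a unit $x$ of $FG$. Then $x^{-1}\sigma(H)x$ is a subgroup of $\V(RG)$ isomorphic to $\Dic_m$. \qed

\end{document}
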